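\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\cp}{\mathsf{p}}
\newcommand{\SLE}{\mathrm{SLE}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title[The Ising model on circle packings and tangential maps]{Conformal invariance of the Ising model on circle packings and tangential maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

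\begin{document}

\begin{abstract}
We prove conformal invariance of the FK-Ising model on tangential maps (s-embeddings), which are plane graphs whose faces are quadrilaterals with inscribed circles. Interfaces converge to $\SLE_{16/3}$, and crossing probabilities converge to the formula of Chelkak and Smirnov. We assume only that the mesh tends to $0$ and that the origami map converges to $0$ or, more generally, to a maximal surface. No assumption is made on angles, degrees, ratios of edge lengths or the size of the smallest face.

For maps obtained from circle packings the condition on the origami map is automatic. Thus every sequence of triangulations, deterministic or random, whose circle packings have vanishing radii carries an explicit Ising model with a conformally invariant scaling limit.
\end{abstract}

\maketitle

\section{Introduction}

A critical planar lattice model is expected to have a conformally invariant scaling limit that does not depend on the lattice. For the Ising model this was proved by Smirnov \cite{Smi} on $\mathbb Z^2$, and by Chelkak and Smirnov \cite{CS} on rhombic lattices with angles bounded below. The proofs use discrete complex analysis, and one would like to know how irregular a graph they can tolerate. The question is pressing for random planar maps, whose natural embeddings have unbounded degrees and faces of very different sizes.

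For harmonic functions, Gurel-Gurevich, Jerison and Nachmias \cite{GJN} showed that no regularity is needed. Discrete harmonic functions on orthodiagonal maps, and in particular on circle packings, converge as soon as the mesh tends to $0$. Their aim was to make discrete complex analysis available for statistical physics on random planar maps. In this paper we carry that program through for the Ising model.

The graphs we use are Chelkak's s-embeddings \cite{Che}, which we call \emph{tangential maps}. Such a map determines a set of Ising couplings and a Lipschitz function $Q$, its origami map. We call a sequence of tangential maps \emph{critical} if its mesh tends to $0$ and $Q$ converges to $0$ or to another maximal surface. Some condition on $Q$ is needed, because off-critical models also have s-embeddings and the mean curvature of the limiting surface acts as a mass \cite{Che}. Our main theorem says that nothing else is needed. The terms in it are defined in Section \ref{sec:terminology}.

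\begin{thm}\label{thm:sle}
Let $(G_n)$ be a critical sequence of tangential maps, and let $\Omega_n$ be Dobrushin domains in $G_n$ that converge to $\Omega$, with uniformizing maps $\psi_n$. Let $\gamma_n$ be the FK-Ising interface in $\Omega_n$. Then $\psi_n^{-1}(\gamma_n)$ converges in law to chordal $\SLE_{16/3}$ in $\DD$, in the uniform topology modulo reparametrization. If $\psi_n$ converges uniformly on $\overline\DD$, then $\gamma_n$ itself converges to chordal $\SLE_{16/3}$ in $\Omega$.
\end{thm}

We deduce this from the convergence of crossing probabilities in domains with arbitrarily rough boundary.

\begin{thm}\label{thm:crossing}
Let $(G_n)$ be a critical sequence of tangential maps, and let $\Omega_n$ be quadrilateral domains in $G_n$ that converge to a quadrilateral of cross-ratio $u\in(0,1)$. Then the probability that the two wired arcs of $\Omega_n$ are joined by an open path converges to
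\[
\frac{1-\sqrt{1-u}}{\sqrt u}\,.
\]
\end{thm}

\noindent{\em Remark.} Take a circle packing of any triangulation and put a spin on each vertex and each face. Couple a vertex to an incident face with strength $J$, where $\sinh^2(2J)$ is the sine of the angle of the face at that vertex. Both theorems apply to this model whenever the radii tend to $0$. See Corollary \ref{cor:packing}, which also covers random maps.

\subsection{Notations and terminology}\label{sec:terminology}
We write $\zeta$ for the coordinate on $\C$, and $\DD$ and $\HH$ for the unit disk and the upper half-plane.

\begin{defn}
A \textbf{tangential map} is a finite connected plane graph with straight edges and simple outer boundary, whose inner faces have the following form. Each is a simple quadrilateral, not necessarily convex, whose four interior angles are bisected by segments inside the face that meet at one point, its \textbf{center}.
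\end{defn}

Such a graph is bipartite, and we call its two classes of vertices \textbf{primal} and \textbf{dual}. Let $z$ be a face with primal vertices $v,v'$ and dual vertices $w,w'$. Its \textbf{primal diagonal} runs from $v$ to $v'$ through the center, and its \textbf{dual diagonal} from $w$ to $w'$. Write $\varphi_v\in(0,\pi)$ for half of the interior angle at $v$. The \textbf{coupling} $J_z>0$ is given by
\begin{equation}\label{eq:J}
\sinh^2(2J_z)=\frac{\sin\varphi_v\,\sin\varphi_{v'}}{\sin\varphi_w\,\sin\varphi_{w'}}\,.
\end{equation}

The bisectors cut each face into four triangles. On the triangle with side $vw$, where $v$ is primal, consider the constant vector field $(v-w)/|v-w|$. Neighboring fields have equal components along their common side. So together they form the gradient of a function $Q$, the \textbf{origami map}, defined up to a constant. It is $1$-Lipschitz along segments, and $Q(v)-Q(w)=|v-w|$ on each edge.

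Let $U\subset\C$ be a simply connected domain. A smooth function $\vartheta:U\to\R$ with $|\nabla\vartheta|<1$ is a \textbf{maximal surface} if its graph has zero mean curvature in Minkowski space. Equivalently, $\zeta$ and $\vartheta$ are harmonic functions of a conformal coordinate $\omega$ for the metric $|d\zeta|^2-d\vartheta^2$. We fix such an $\omega$, an orientation-preserving diffeomorphism of $U$ onto a plane domain. On a first reading one may take $\vartheta=0$ and $\omega=\zeta$.

\begin{defn}
A sequence $(G_n)$ of tangential maps is \textbf{critical} in $U$ if there is a maximal surface $\vartheta$ such that, for every compact $K\subset U$:
\begin{itemize}
\item the inner faces of $G_n$ cover $K$ for large $n$;
\item the largest diameter of a face meeting $K$ tends to $0$; and
\item the origami maps $Q_n$ converge to $\vartheta$ uniformly on $K$.
\end{itemize}
\end{defn}

A \textbf{wired arc} is a walk along primal diagonals, and a \textbf{free arc} is a walk along dual diagonals. A \textbf{Dobrushin domain} is a bounded simply connected domain whose boundary, traced once, consists of an edge $a$, a free arc, an edge $b$ and a wired arc. In a \textbf{quadrilateral domain} the boundary consists, counterclockwise, of
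\[
A_1,\ e_1,\ A_2,\ e_2,\ A_3,\ e_3,\ A_4,\ e_4,
\]
where $A_1,A_3$ are wired arcs, $A_2,A_4$ are free arcs, and the $e_j$ are distinct edges. Boundary points are always understood as prime ends, so a vertex that the boundary visits twice counts as two vertices. A face whose interior lies in the domain is \textbf{full}. The rest of the domain consists of \textbf{half-faces}. Each is bounded by a boundary diagonal and two edges, which meet at its \textbf{apex}.

The \textbf{FK-Ising model} declares the primal diagonal of each full face open or closed. A configuration has probability proportional to
\[
2^{\#\text{clusters}}\prod_{z\text{ open}}(e^{2J_z}-1),
\]
where each wired arc counts as one vertex. We use its standard properties (Markov property, monotonicity, duality, and the coupling with the spin model) as found in \cite{Gri}. In a quadrilateral domain, $\cp(\Omega)$ is the probability that $A_1$ and $A_3$ lie in the same cluster.

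A dual diagonal is open when the primal one is closed, and boundary diagonals are open. In a Dobrushin domain, the \textbf{interface} is a smooth simple curve through midpoints of edges that starts at $a$. It leaves each face or half-face through the other edge on the same side of the open diagonal, until it ends at $b$.

Domains $\Omega_n$ \textbf{converge} to $\Omega$ if they lie in a fixed compact subset of $U$ and converge in the Carath\'eodory sense. That is, there are homeomorphisms $\psi_n:\DD\to\Omega_n$, with $\omega\circ\psi_n$ holomorphic, that converge locally uniformly to a homeomorphism $\psi:\DD\to\Omega$, and the preimages of the marked edges converge to distinct points of $\partial\DD$. For quadrilaterals call these points $x_1,\dots,x_4$. The \textbf{cross-ratio} $u$ is defined by requiring that a M\"obius map send $(x_4,x_1,x_2,x_3)$ to $(0,u,1,\infty)$.

\subsection{Previous work}
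The convergence of interfaces on $\mathbb Z^2$ combines Smirnov's observable \cite{Smi} with the precompactness theory of \cite{KS}; see \cite{CDHKS}. Chelkak and Smirnov \cite{CS} treated rhombic lattices with angles bounded below. They also found the formula of Theorem \ref{thm:crossing}, in a different normalization.

Lis \cite{Lis} defined the model on circle patterns and proved that it is critical under bounded geometry. Chelkak \cite{Che} introduced s-embeddings and proved convergence when all edges have length of order $\delta$, all angles are bounded below, and $Q=O(\delta)$. Park \cite{Park} obtained $\SLE_{16/3}$ on s-embeddings approximating a maximal surface. As far as we know, all convergence theorems in this line assume local regularity of the embedding.

Crossing bounds, without a scaling limit, are known more generally. Mahfouf \cite{Mah} proved them under a Lipschitz condition on $Q$ together with the condition \textsc{Exp-Fat} of \cite{CLR}, which limits the occurrence of exponentially thin faces. Chelkak and Wei \cite{CW} proved stronger bounds under bounded geometry, and note that it is unknown whether \textsc{Exp-Fat} is necessary. Theorem \ref{thm:crossing} shows that it is not needed for critical sequences. We do not settle the question for general Lipschitz limits of $Q$. We also obtain no rate of convergence, and we make no claim about convergence of the fermionic observable itself.

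We use several existing ideas. The algebra of Section \ref{sec:spinors} is from \cite{Che}. The tilings by non-convex quadrilaterals that we use are the S-graphs of that paper, which are related to the T-graphs of \cite{KeS}. The comparison principle behind Lemma \ref{lem:comparison} is due to Park and appears in \cite{Che}. Passing from a comparison principle to a limit by half-relaxed limits is the method of Barles and Souganidis \cite{BS}. Index arguments have a long history in circle packing \cite{HS}. Step 2 of Section \ref{sec:runge} is a discrete version of the classical gradient bound for saddle surfaces under the three-point condition \cite[Ch.~12]{GT}.

\subsection{Organization of paper and proof overview}
Section \ref{sec:packing} builds tangential maps from circle packings; nothing later depends on it. Section \ref{sec:prelim} contains preliminaries.

The usual proofs establish regularity of the fermionic observable $F$ and then identify its limit. We never estimate $F$. We work only with the bounded function $H$, a discrete version of $\re\int F^2$, and show that its limit is a viscosity solution of a boundary value problem. For this we need test functions, namely discrete holomorphic functions that approximate a given holomorphic function uniformly on all faces, however thin.

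These are built in Sections \ref{sec:cauchy} and \ref{sec:runge}. The main tool is a Cauchy estimate, proved by the argument principle. It bounds a discrete holomorphic function by the oscillation of its primitive. The corresponding estimate of \cite{CLR} allows the alternative that the function is exponentially large, and \textsc{Exp-Fat} serves to exclude it.

Section \ref{sec:observable} defines $H$ and proves the comparison principle. Section \ref{sec:crossing} proves Theorem \ref{thm:crossing}. There the comparison principle yields harmonicity of the limit, its boundary values, and the sign of its normal derivative, with no prior crossing estimate. In Section \ref{sec:sle} we use crossing probabilities as martingales to prove Theorem \ref{thm:sle}. We have no control below the mesh scale, so in place of \cite{KS} we use a theorem of Sheffield and Sun \cite{SS}.

\section{Tangential representations of planar maps}\label{sec:packing}

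A \textbf{kite map} is a tangential map each of whose faces is symmetric about the line through its primal vertices. Any quadrilateral with this symmetry has concurrent bisectors. All edges at a primal vertex $v$ have the same length $r_v$, so we may take $Q(v)=r_v$, and $Q=0$ at dual vertices. Hence \emph{a sequence of kite maps covering $U$ is critical, with $\vartheta=0$, as soon as its mesh tends to $0$.} This includes rhombic lattices with arbitrary angles and the circle patterns of \cite{Lis}.

Let $M$ be a finite simple triangulation with boundary together with a circle packing, or a finite simple $3$-connected planar map together with a double circle packing. Join the centers of tangent vertex circles by segments. Each inner face $f$ of $M$ becomes a convex polygon. It has an inscribed circle, which touches its sides at the tangency points of the packing \cite[Section 2]{GJN}.

Take the centers of the vertex circles and of the inscribed circles as primal vertices, and the tangency points as dual vertices. Join each center to the tangency points on its circle. The result is a kite map with one face for each pair consisting of a vertex $v$ of $M$ and an incident inner face $f$.

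If $f$ has angle $\theta_{vf}$ at $v$, this kite has primal half-angles $\theta_{vf}/2$ and $(\pi-\theta_{vf})/2$, and dual half-angles $\pi/4$. So \eqref{eq:J} becomes
\begin{equation}\label{eq:Jpacking}
\sinh^2(2J_{vf})=\sin\theta_{vf}\,.
\end{equation}
The edge lengths of the kite map are radii of circles, and we obtain the following.

\begin{cor}\label{cor:packing}
Let $M_n$ be maps packed as above. Suppose that every compact $K\subset U$ is eventually covered by their inner faces, and that the largest radius of a vertex circle or inscribed circle meeting $K$ tends to $0$. Then Theorems \ref{thm:sle} and \ref{thm:crossing} hold, with the standard conformal structure, for the couplings \eqref{eq:Jpacking} on the vertex--face incidence graph of $M_n$.

If the maps and domains are random and the hypotheses hold in probability, then the conclusions hold in probability for the conditional laws given the maps and domains.
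\end{cor}

The last statement follows by passing to almost surely convergent subsequences. For a triangulation it suffices to bound the vertex radii. In that case, summing out the spins on the faces by the star--triangle transformation leaves a ferromagnetic nearest-neighbor model on $M_n$ itself.

The condition on the radii is verified for the discrete mating-of-trees maps in \cite{GJN2}. See \cite{HY,HWWM} for the circle packings of tree-weighted maps and of uniform simple triangulations. Note that our couplings are read off from the packing, and that the map is not reweighted by the Ising partition function.

\section{Preliminaries}\label{sec:prelim}

\subsection{Spinors and s-holomorphic functions}\label{sec:spinors}
A \textbf{root} of an edge with primal end $v$ and dual end $w$ is a square root $\chi$ of $v-w$. Rotating one side of an angle of a face to the other side, through the face, carries the roots of the first edge to those of the second, up to positive factors. We call the corresponding roots \textbf{adjacent}. Their arguments differ by the half-angle. Following adjacent roots once around a face or an interior vertex turns $\chi$ into $-\chi$.

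A \textbf{spinor} is a real function $X$ on the roots of the edges with $X(-\chi)=-X(\chi)$. It \textbf{changes sign} at an angle if it has opposite signs on adjacent roots there. A spinor without zeros changes sign an odd number of times around each interior vertex.

We call $X$ \textbf{s-holomorphic} on a face $z$ if, for some $F(z)\in\C$,
\[
X(\chi)=\re\big(F(z)\chi\big)\quad\text{on the four edges of }z.
\]
The values on two consecutive edges determine $F(z)$. We pass freely between $X$ and $F$. For $a\in\C$, the constant function $a$ corresponds to $X_a(\chi)=\re(a\chi)$. Given $X$, we call $a$ \textbf{generic} if $X-X_a$ has no zeros. This excludes only finitely many lines of values of $a$.

\begin{lemma}\label{lem:propagation}
Let $\chi_j$, with $\chi_{j+4}=-\chi_j$, be successive adjacent roots around a face $z$, and write $X_j=X(\chi_j)$. Put $p_j=1/\cosh 2J_z$ if the vertex between the $j$-th and $(j+1)$-th edges is primal, and $p_j=\tanh 2J_z$ if it is dual. Then $X$ is s-holomorphic on $z$ if and only if
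\begin{equation}\label{eq:propagation}
X_j=p_{j-1}X_{j-1}+p_jX_{j+1}\qquad\text{for all }j.
\end{equation}
\end{lemma}

\begin{proof}
List the edges counterclockwise. At each step $\arg\chi_j$ decreases by a half-angle $\varphi_j$, and the four half-angles sum to $\pi$. Hence
\[
\chi_2=A\chi_1+B\chi_3,\qquad \chi_4=A'\chi_3-B'\chi_1
\]
with positive coefficients. Since $\zeta$ and $Q$ return to their initial values around $z$, the alternating sums of $\chi_j^2$ and of $|\chi_j|^2$ vanish. So $X_1^2+X_3^2=X_2^2+X_4^2$ whenever $X_j=\re(F\chi_j)$.

The map $(X_1,X_3)\mapsto(X_2,X_4)$ is therefore orthogonal, which gives $A=A'$, $B=B'$ and $A^2+B^2=1$. This map and its inverse give \eqref{eq:propagation}, for $X$ and for $\chi$ itself, with $p_1=p_3=A$ and $p_2=p_4=B$.

Taking the cross product of the relation for $\chi_j$ with $\chi_j$ shows that the quantity $p_j|\chi_j\chi_{j+1}|\sin\varphi_j$ does not depend on $j$. Thus
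\[
(A/B)^2=\frac{\sin\varphi_2\sin\varphi_4}{\sin\varphi_1\sin\varphi_3},
\]
and \eqref{eq:J} identifies $A$ and $B$. Conversely, a solution of \eqref{eq:propagation} is determined by $X_1$ and $X_3$.
\end{proof}

If $X$ is s-holomorphic on the faces meeting a simply connected open set, we define there, up to constants,
\begin{equation}\label{eq:primitives}
I[X]=\int F\,d\zeta+\overline F\,dQ,\qquad H[X]=\frac12\int \re(F^2\,d\zeta)+|F|^2\,dQ\,.
\end{equation}
Along an edge from a dual to a primal vertex, the increments are $2X(\chi)\chi$ and $X(\chi)^2$ respectively, computed from either side. So both forms are closed.

Let $v$ be a vertex of $z$, with neighbors $v_1,v_2$ in $z$ and opposite vertex $v'$. Let $p$ be the weight of $v$ in Lemma \ref{lem:propagation}, and put $q=\sqrt{1-p^2}$. For a function $P$ on the vertices set
\[
L_{z,v}P=q^2\big(P(v')-P(v)\big)+p^2\big(P(v_1)-P(v)\big)+p^2\big(P(v_2)-P(v)\big).
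\]
Let $X_1,X_2$ be the values of $X$ on adjacent roots at this angle. Put $s=1$ if $v$ is primal and $s=-1$ if $v$ is dual. We have $H[X](v)-H[X](v')=s(X_2^2-X_3^2)$, where $qX_3=X_2-pX_1$. Expanding gives
\begin{equation}\label{eq:L}
L_{z,v}H[X]=-2sp\,X_1X_2\,.
\end{equation}

\subsection{The argument principle}
A \textbf{dart} is a simple quadrilateral with one reflex angle. Its reflex vertex is a convex combination, with positive coefficients, of the other three.

\begin{lemma}\label{lem:dart}
Let $X$ be s-holomorphic and without zeros on a face $z$. Then $X$ changes sign at exactly one angle of $z$, and $I[X]$ maps $\partial z$ onto the positively oriented boundary of a dart. A vertex with half-angle $\varphi$ goes to an angle $\varphi+\pi$ if $X$ changes sign there, and to an angle $\varphi$ otherwise.
\end{lemma}

\begin{proof}
The roots turn monotonically through a total angle $\pi$, so $\re(F\chi_j)$ changes sign once. The two sides issuing from the image of a vertex are $-2sX_1\chi_1$ and $-2sX_2\chi_2$, which gives the stated angles. These sum to $2\pi$, and none is a multiple of $\pi$. So the image is a non-degenerate closed quadrilateral of turning number $1$, and is therefore simple and positively oriented.
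\end{proof}

For $X$ without zeros, let $\Psi[X]$ equal $I[X]$ on the edges and map each face homeomorphically onto its dart. Then $\Psi[X]$ is an orientation-preserving local homeomorphism away from the vertices. If $X$ changes sign $m$ times around a vertex, the image angles there sum to $\pi+m\pi$. Hence
\begin{equation}\label{eq:degree}
\text{the local degree of $\Psi[X]$ at that vertex is }(m+1)/2 .
\end{equation}
For a disk $B$, the winding number of $\Psi[X](\partial B)$ about a point is thus the number of its preimages in $B$, counted with these positive multiplicities. On each face, $|\Psi[X]-I[X]|$ is at most the diameter of the image of the face under $I[X]$.

\subsection{Conformal maps and subharmonic functions}
We use two classical facts about a conformal map $\psi$ of $\DD$; see \cite{Pom}. First, the theorems of Beurling and Koebe give
\begin{equation}\label{eq:beurling}
\diam\psi^{-1}(A)\le C\big(\diam A/|\psi'(0)|\big)^{1/2}\quad\text{for connected }A\subset\psi(\DD).
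\end{equation}
Second, Wolff's lemma says that for $\xi\in\partial\DD$ and small $\rho$ there is $\rho'\in(\rho,\sqrt\rho)$ such that $\psi(\DD\cap\partial B(\xi,\rho'))$ has length at most $C(\log 1/\rho)^{-1/2}$. Here $C$ depends only on the area of $\psi(\DD)$.

Our test functions cannot have simple saddles. The next lemma, which uses a device found in \cite{IS}, shows that this does no harm.

\begin{lemma}\label{lem:test}
Let $w\ge0$ be bounded and upper semicontinuous on an open set, and not subharmonic. Then there are a point $x$ with $w(x)>0$ and a polynomial $g$ such that $w-\frac12\re\int g^2\,d\zeta$ has a strict local maximum at $x$.
\end{lemma}

\begin{proof}
There is a real quadratic polynomial $\phi$ with $\Delta\phi<0$ such that $w-\phi$ has a strict local maximum at some point $x$.

We first arrange that $\nabla\phi(x)\ne0$. Otherwise, in suitable orthogonal coordinates $(s,t)$ centered at $x$, we have $\phi=\phi(x)-As^2+Bt^2$ with $A>0$. For small $\eta>0$, the function $w-\phi+\eta|s|$ has a local maximum at a nearby point $(s_0,t_0)$. Let $\pm$ be the sign of $s_0$, chosen arbitrarily if $s_0=0$. Then $w-(\phi\mp\eta s)$ also has a local maximum there, and the $s$-derivative of $\phi\mp\eta s$ at that point is $-2As_0\mp\eta\neq0$. Replace $\phi$ and $x$ accordingly.

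Now $w(x)>0$, since otherwise $\phi$ would have a local minimum at $x$. Write
\[
\phi=\phi(x)+\re\big(a_1(\zeta-x)+a_2(\zeta-x)^2\big)-c|\zeta-x|^2,
\]
where $a_1\ne0$ and $c>0$. Choose $g$ affine with $\frac12g^2=a_1+2a_2(\zeta-x)+O(|\zeta-x|^2)$. The term $c|\zeta-x|^2$ dominates the cubic error and makes the maximum strict.
\end{proof}

\section{A Cauchy estimate}\label{sec:cauchy}

The following bound holds on every face, whatever its size or shape.

\begin{prop}\label{prop:cauchy}
Let $\kappa<1$ and $R\ge32\e/(1-\kappa)$. Suppose that the disk $B=B(x,R)$ is covered by faces of diameter at most $\e$, and that
\[
|Q(\zeta)-Q(\zeta')|\le\kappa|\zeta-\zeta'|+\e\qquad\text{on }B.
\]
Let $X$ be s-holomorphic on the faces meeting $B$, and let $A$ be the diameter of $I[X](B)$. Then for each face $z$ containing $x$,
\[
|F(z)|\le\frac{16A}{(1-\kappa)R}\,.
\]
\end{prop}

The idea is that if $F$ takes a large value $a$, then $I[X-X_a]$ has a branch point, which Rouch\'e's theorem forbids. The branch point comes from the next lemma.

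\begin{lemma}\label{lem:three}
Let $X$ be s-holomorphic on the faces around a vertex $v$. Suppose that $F$ is not constant on these faces and equals $a_0$ on one of them. Then there are generic $a$, arbitrarily close to $a_0$, such that $X-X_a$ changes sign at least three times around $v$.
\end{lemma}

\begin{proof}
The spinor $Y=X-X_{a_0}$ vanishes on two consecutive edges at $v$, but not on all of them. So there are successive adjacent roots $\chi_0,\chi_1,\chi_2$ around $v$ with $Y(\chi_0)\neq0$ and $Y(\chi_1)=Y(\chi_2)=0$.

Since $\chi_1$ and $\chi_2$ are linearly independent over $\R$, there is an open cone of $b$ for which $X_b(\chi_1)$ has the sign of $Y(\chi_0)$ and $X_b(\chi_2)$ has the opposite sign. For small $b$ in this cone with $a_0+b$ generic, $Y-X_b$ alternates in sign on $\chi_0,\chi_1,\chi_2$. The total number of sign changes is odd, so it is at least three.
\end{proof}

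\begin{proof}[Proof of Proposition \ref{prop:cauchy}]
Put $M=16A/((1-\kappa)R)$. Let $a$ be generic with $|a|>M$, and let $\Psi=\Psi[X-X_a]$. We have $I[X-X_a]=I[X]-a\zeta-\bar aQ$. So for a vertex $v\in B(x,R/2)$ and $|\zeta-v|=R/4$,
\[
|\Psi(\zeta)-\Psi(v)+a(\zeta-v)|\le 2A+|a|(\kappa R/4+4\e)<|a|R/4 .
\]
The image of this circle therefore winds once around $\Psi(v)$. By \eqref{eq:degree}, $X-X_a$ changes sign exactly once around $v$.

If $F\equiv F(z)$ on the faces meeting $B(x,R/4)$, then $A\ge|F(z)|((1-\kappa)R/2-\e)$, which gives the bound. Otherwise there is a vertex $v\in B(x,R/2)$ around which $F$ takes the value $F(z)$ and is not constant. Lemma \ref{lem:three} and the previous paragraph then give $|F(z)|\le M$.
\end{proof}

\section{Approximation of holomorphic functions}\label{sec:runge}

From now on $(G_n)$ is a critical sequence in $U$. This section constructs the test functions.

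\begin{prop}\label{prop:barrier}
Let $g$ be a holomorphic function of $\omega$ near $x_0\in U$. There are a neighborhood of $x_0$ and, for large $n$, s-holomorphic spinors $Y_n$ without zeros on the faces of $G_n$ meeting it, such that, with suitable additive constants,
\[
H[Y_n]\longrightarrow\frac12\re\int g^2\,d\omega\qquad\text{uniformly on that neighborhood.}
\]
\end{prop}

We first describe the continuous limit of \eqref{eq:primitives}, following \cite{Che}. Write $\partial=\partial/\partial\omega$. The functions $\partial\zeta$, $\partial\bar\zeta$ and $\partial\vartheta$ are holomorphic in $\omega$. They satisfy $\partial\zeta\,\partial\bar\zeta=(\partial\vartheta)^2$ and $|\partial\zeta|>|\partial\bar\zeta|$. So they equal $\alpha^2$, $\beta^2$ and $\alpha\beta$ for holomorphic $\alpha,\beta$ with $|\alpha|>|\beta|$. If $\vartheta=0$, then $\alpha=1$ and $\beta=0$.

At each point, $F\mapsto g=\alpha F+\beta\overline F$ is a real-linear bijection, and
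\begin{equation}\label{eq:weierstrass}
F\,d\zeta+\overline F\,d\vartheta=\alpha g\,d\omega+\overline{\beta g}\,d\bar\omega,\qquad
\re(F^2d\zeta)+|F|^2d\vartheta=\re(g^2d\omega).
\end{equation}
For bounded measurable $F$, the first form is closed exactly when $\alpha\,\bar\partial g=\overline{\beta\,\bar\partial g}$. This holds exactly when $g$ is holomorphic. In that case we write $F_g$ for $F$ and $I_g$ for a primitive of the form. The function $\re I_g=\re\int(\alpha+\beta)g\,d\omega$ is harmonic in $\omega$ and determines $g$.

\begin{proof}[Proof of Proposition \ref{prop:barrier}]
After a rotation, no edge of any $G_n$ is horizontal. Then the constant spinor $\re\chi$ has no zeros.

\smallskip
\emph{Step 1: a Dirichlet problem.}
On a small disk around $x_0$ we have $|\nabla\vartheta|\le\kappa<1$, so $\Phi=\zeta+\vartheta$ is an orientation-preserving diffeomorphism there. The maps $\Phi_n=\Psi[\re\chi]$ equal $\zeta+Q_n$ on the edges and converge uniformly to $\Phi$.

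Fix a small open disk $D$ centered at $\Phi(x_0)$. By the argument principle, for large $n$ each point of a fixed neighborhood of $\overline D$ has exactly one preimage under $\Phi_n$, counted with multiplicity. So the darts of $\Phi_n$ tile this neighborhood, and each vertex is the reflex vertex of exactly one dart. Draw in each dart the diagonal from its reflex vertex. We obtain a plane graph with straight edges, and we identify the vertices of $G_n$ with their images.

Each vertex $y\in D$ is a convex combination $\sum_{i=1}^3\lambda_iy_i$ of the other corners of the dart in which it is reflex. If the segment $yy_i$ reaches $\partial D$, move $y_i$ back to the point where it does, and adjust the $\lambda_i>0$ so that the identity remains true. Call the $y_i$ the successors of $y$. Call a function $f$ \emph{balanced} if $f(y)=\sum\lambda_if(y_i)$ at every vertex $y\in D$. Affine functions are balanced.

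If $f$ is balanced, then from every $y$ there is a path of successors to $\partial D$ along which $f\ge f(y)$. Indeed, among the points reachable by such paths take one that maximizes $f$ and, subject to this, the real part. If it were in $D$, its three successors would have the same value of $f$, and one of them would have larger real part.

So balanced functions obey the maximum principle, and the Dirichlet problem has a unique solution. Let $u_n$ be balanced and equal to $b=\re I_g\circ\Phi^{-1}$ on $\partial D$.

Fix $y_0\in\partial D$. The function $b$ is smooth, and $|y-y_0|^2$ agrees on $\partial D$ with an affine function of $y$. So on $\partial D$ the function $b$ lies between two affine functions of bounded slope that agree with it at $y_0$. The maximum principle gives
\begin{equation}\label{eq:bdry}
|u_n(y)-b(y_0)|\le C|y-y_0|,
\end{equation}
with $C$ independent of $n$ and $y_0$.

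On a dart $z$ contained in $D$, the balance condition says that $u_n$ agrees at the four corners with an affine function $\re(F_n(z)y)+\text{const}$. An edge with root $\chi$ has image vector $2\chi\re\chi$, so the increment of $u_n$ along it is $2\re(F_n(z)\chi)\re\chi$. Hence $\re(F_n(z)\chi)$ is the same from both sides of the edge. Thus $F_n$ defines an s-holomorphic spinor $X_n$, and we may take $\re I[X_n]=u_n$ at the vertices.

\smallskip
\emph{Step 2: $F_n$ is bounded.}
Let $D_n\subset D$ be concentric disks that exhaust $D$, chosen so that every dart touching a dart that meets $D_n$ lies in $D$. Choose $M$ so large that, for $|a|>M$, the function $b(y)-\re(ay)$ has only one local maximum and one local minimum on the circle $\partial D$. We show that $F_n$ is bounded, uniformly in $n$, on the darts meeting $D_n$.

If $F_n$ is constant on these darts, this follows from $|u_n|\le\max|b|$. Otherwise we claim that $|F_n|\le M$. If not, Lemma \ref{lem:three} gives a vertex $v$ and a generic $a$ with $|a|>M$ such that $Y=X_n-X_a$ changes sign at least three times around $v$.

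Let $f(y)=u_n(y)-\re(ay)+\text{const}$, normalized so that $f(v)=0$. At the neighbor of $v$ along an edge with root $\chi$, its value is $-2sY(\chi)\re\chi$, where $s=\pm1$ is the type of $v$. Around $v$, the spinor $\re\chi$ changes sign only at the reflex angle. There are two cases.
\begin{itemize}
\item If $Y$ does not change sign at the reflex angle, then $f$ changes sign at least four times around $v$.
\item If it does, then $f$ has the same sign at the ends of the two sides of that angle. By balance it has the opposite sign at the end of the diagonal. Again there are at least four changes.
\end{itemize}

So $v$ has neighbors $w_1,\dots,w_4$, in cyclic order, with $f>0$ at $w_1,w_3$ and $f<0$ at $w_2,w_4$. Each is joined to $\partial D$ by a path on which $f$ keeps its sign. By the choice of $M$, the sets $\{f>0\}$ and $\{f<0\}$ on $\partial D$ are arcs. Hence $w_1$ is joined to $w_3$, and $w_2$ to $w_4$, by disjoint curves that avoid $v$ and do not cross its edges. The first curve, closed up through $v$, separates $w_2$ from $w_4$. This is a contradiction.

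\smallskip
\emph{Step 3: the limit.}
By Step 2, the functions $I[X_n]$ are uniformly Lipschitz along segments in $\Phi_n^{-1}(D_n)$. Normalize their imaginary parts at $x_0$, and let $I$ be a subsequential limit on $V=\Phi^{-1}(D)$. By \eqref{eq:bdry}, $\re I=\re I_g$ on $\partial V$.

At a point where $I$ is differentiable, \eqref{eq:weierstrass} lets us write
\[
dI=a\,d\zeta+\bar a\,d\vartheta+c\,d\bar\omega\qquad\text{with }a,c\in\C.
\]
If $c\neq0$, then $I-a\zeta-\bar a\vartheta$ maps a small circle around this point to a curve with winding number $-1$ about the image of the point. But this function is the locally uniform limit of $\Psi[X_n-X_{a_n}]$ for generic $a_n\to a$, and these maps have only nonnegative winding numbers. So $c=0$ almost everywhere.

It follows that $I=I_{\tilde g}$ for a holomorphic $\tilde g$. The harmonic functions $\re I_{\tilde g}$ and $\re I_g$ have the same boundary values, so $\tilde g=g$. Thus $I[X_n]\to I_g$ locally uniformly, up to a constant.

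Fix $x\in V$ and a small $R$, and apply Proposition \ref{prop:cauchy} on $B(x,R)$ to $F_n-F_g(x)$. Its primitive converges to a function whose oscillation on this disk is $O(R^2)$. Hence $|F_n-F_g(x)|\le CR+o(1)$ on the faces containing $x$, uniformly for $x$ in compact sets. So $F_n\to F_g$ locally uniformly.

The $Q_n$ are $1$-Lipschitz and converge uniformly, so we may pass to the limit in \eqref{eq:primitives} along segments. By \eqref{eq:weierstrass}, $H[X_n]\to\frac12\re\int g^2d\omega$ uniformly near $x_0$. Finally, take $Y_n=X_n-X_{a_n}$ with generic $a_n\to0$.
\end{proof}

\section{The observable and the comparison principle}\label{sec:observable}

The next lemma is the four-point observable of \cite{CS}, in the spin--disorder form of \cite{KC,CCK}.

\begin{lemma}\label{lem:observable}
Let $\Omega$ be a quadrilateral domain, let $\cp=\cp(\Omega)$, and put $\varkappa=(2\cp/(1+\cp^2))^2$. There is a spinor $X$ on the edges of $\Omega$, including the marked edges, such that:
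\begin{enumerate}[label=(\roman*)]
\item $X$ is s-holomorphic on each full face;
\item $X$ has equal values on adjacent roots at the apex of each half-face;
\item the function $H$ on the vertices, with increment $X^2$ from the dual to the primal end of each edge, can be normalized to equal $1,0,\varkappa,\varkappa$ on $A_1,A_2,A_3,A_4$ respectively.
\end{enumerate}
\end{lemma}

\begin{proof}
Contract each arc to a single vertex. Consider the Ising model on the primal vertices with couplings $J_z$ on the full faces. Write $\sigma_1,\sigma_3$ for the spins of $A_1,A_3$, so that $\langle\sigma_1\sigma_3\rangle=\cp$.

Take an edge $vw$ with $v$ primal. Let $\ell$ be a set of full faces whose dual diagonals have boundary $w+A_2$ modulo $2$. Let $\mu_\ell=\prod_{z\in\ell}\exp(-2J_z\sigma\sigma')$, where $\sigma,\sigma'$ are the two spins of $z$. Set
\[
X(vw,\ell,\pm)=\pm\frac{\langle\sigma_v\,\mu_\ell\,(\sigma_1+\cp\,\sigma_3)\rangle}{1+\cp^2}\,.
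\]
Two choices of $\ell$ differ by the edge boundary of a set $S$ of primal vertices containing neither $A_1$ nor $A_3$. Flipping the spins in $S$ shows that the expectation changes sign exactly when $v\in S$. Identify triples according to this rule. Each edge then has two classes of triples, with opposite values of $X$.

We transport these classes across the angles of a full face $z$ as follows. At a primal vertex, add $z$ to $\ell$ modulo $2$. At a dual vertex, keep $\ell$, and reverse the sign if $z\in\ell$. At the apex of a half-face, change nothing. These rules respect the identification.

The monodromy is $-1$ around each full face. It is $-1$ around each interior dual vertex, where $\ell$ has odd degree. It is $-1$ around each interior primal vertex $v$, where $\ell$ changes by the boundary of $\{v\}$. Roots have the same monodromy, and these cycles generate all cycles because $\Omega$ is simply connected. So the classes can be identified with the roots, compatibly with transport, and $X$ is a spinor satisfying (ii).

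The identity $e^{\mp2J\sigma\sigma'}=\cosh2J\mp\sigma\sigma'\sinh2J$ gives \eqref{eq:propagation}, and hence (i). By (i) and (ii), $H$ is well defined and constant on each arc.

Taking $\ell=\varnothing$ gives $X^2=1$ on $e_1$ and $X^2=\varkappa$ on $e_2$. On $e_3$, take $\ell$ to be the edge boundary of $\{A_3\}$ and flip $\sigma_3$. The expectation becomes $\langle-\sigma_1\sigma_3+\cp\rangle=0$. This proves (iii).
\end{proof}

Let $Y$ be s-holomorphic and without zeros on the faces of the map around a set $S$ of vertices of $\Omega$. We say that $v\in S$ is \textbf{extremal} in $S$ if it minimizes $H-H[Y]$ on $S$ and, among the minimizers, maximizes $H[Y]$.

\begin{lemma}\label{lem:comparison}
Let $v$ be extremal among the vertices of a full face $z$. If $v$ is primal, then $Y$ does not change sign at the angle of $z$ at $v$. If $v$ is dual, then $X$ does not change sign there.
\end{lemma}

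\begin{proof}
Put $P=H-H[Y]$. By minimality and \eqref{eq:L},
\[
0\le L_{z,v}P=-2sp\,(X_1X_2-Y_1Y_2),
\]
with equality only if $P$ is constant on the vertices of $z$.

Suppose $v$ is primal and $Y_1Y_2<0$. Comparing $P$ at $v$ and at its two neighbors gives $|X_i|\le|Y_i|$. So equality holds, and $P$ is constant. But $L_{z,v}H[Y]>0$ by \eqref{eq:L}, so $H[Y]$ is larger at another vertex of $z$. This contradicts extremality.

Suppose $v$ is dual and $X_1X_2<0$. Now $|X_i|\ge|Y_i|$, and again $P$ is constant. Since $H[Y]$ is larger at the two primal vertices, we have the same contradiction.
\end{proof}

\begin{cor}\label{cor:comparison}
Let $v$ be an interior vertex that is extremal among the vertices of the faces and half-faces around it. Then $v$ is the apex of a half-face on a free arc, and $H(v)$ is at least the value of $H$ on that arc.
\end{cor}

\begin{proof}
If $v$ were dual, then $|X|\ge|Y|>0$ on its edges, so $X$ would change sign at one of its angles. Lemma \ref{lem:comparison} excludes this in a full face, and Lemma \ref{lem:observable}(ii) excludes it in a half-face.

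So $v$ is primal, and the sign change of $Y$ at $v$ must occur in a half-face. That half-face lies on a free arc, and $H(v)$ exceeds the value on the arc by a square.
\end{proof}

Taking $Y=X_a$ and letting $a\to0$ gives a \textbf{minimum principle}. For any set $S$ of vertices, the minimum of $H$ on $S$ is attained at a boundary vertex, at an apex as in the corollary, or at a vertex sharing a face or half-face with a vertex outside $S$.

Exchanging primal and dual vertices exchanges wired and free arcs. It multiplies the roots by $i$, and it reverses the signs of $Q$, $\vartheta$ and $H$. Criticality and properties (i) and (ii) are preserved. So each statement about minima, here and below, has a dual statement about maxima. In particular, $0\le H\le1$.

\section{Proof of Theorem \ref{thm:crossing}}\label{sec:crossing}

From now on we draw all maps in the coordinate $\omega$ and rename this coordinate $\zeta$. The edges are no longer straight. This plays no role, since we use only Proposition \ref{prop:barrier}, Section \ref{sec:observable}, and the fact that faces are small.

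Let $H_n$ and $\varkappa_n$ be given by Lemma \ref{lem:observable} for $\Omega_n$. Passing to a subsequence, assume that $\varkappa_n\to\varkappa$. Solving $(2\cp/(1+\cp^2))^2=u$ for $\cp\in[0,1]$ gives the formula in the theorem. So it suffices to prove that $\varkappa=u$.

\subsection{Subharmonic limits}
Let $V\subset U$ be open, and let $U_n$ be a union of components of $\Omega_n\cap V$. We assume one of the following.
\begin{itemize}
\item All boundary points of $\Omega_n$ accessible from $U_n$ within $V$ lie on a single arc, on which $H_n$ converges to $m$.
\item There are no such points, and $m$ is arbitrary.
\end{itemize}
Write $\overline U_n$ for $U_n$ together with these boundary points. For $x\in V$, define
\[
w(x)=\lim_{r\downarrow0}\ \limsup_{n\to\infty}\ \max\big\{(m-H_n(v))_+:v\in U_n\cap B(x,r)\big\},
\]
where $v$ runs over vertices and $\max\varnothing=0$. This function is bounded, nonnegative and upper semicontinuous.

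\begin{lemma}\label{lem:subharmonic}
The function $w$ is subharmonic on $V$.
\end{lemma}

\begin{proof}
If not, Lemma \ref{lem:test} gives $x$ with $w(x)>0$ and $k=\frac12\re\int g^2d\zeta$ such that $w-k$ has a strict local maximum at $x$. Proposition \ref{prop:barrier}, applied to $ig$, gives $Y_n$ with $H[Y_n]\to-k$ near $x$.

Pass to a subsequence along which the value $w(x)$ is attained. Let $v_n$ be extremal among the vertices of $\overline U_n$ in a small closed disk around $x$. The minimum of $H_n-H[Y_n]$ is at most $m-(w-k)(x)+o(1)$. Along any sequence of vertices tending to a point $y$, the lower limit of this function is at least $m-(w-k)(y)$. Hence $v_n\to x$ and $H_n(v_n)\to m-w(x)<m$.

For large $n$, then, $v_n$ is an interior vertex, and $H_n(v_n)$ is below the value on any arc that it adjoins. This contradicts Corollary \ref{cor:comparison}.
\end{proof}

\begin{lemma}\label{lem:boundary}
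If $x\in V$ and $\dist(x,\partial\Omega_n)\to0$, then $w(x)=0$.
\end{lemma}

\begin{proof}
Take $x=0$, and pass to a subsequence along which vertices $v_n\to0$ of $U_n$ realize the value $w(0)$. Fix a small $r>0$, and let $M_r$ be the supremum of $w$ on $B(0,4r)$.

The set $\partial\Omega_n$ is connected and has diameter bounded below. So it contains a path $\Gamma_n$ from near $0$ to the boundary of the square $[-r,r]^2$, staying in this square. Along a further subsequence the path always ends on the same side, say the top. Let $\tilde w\le w$ be the limit function for this subsequence. Then $\tilde w(0)=w(0)$.

The path $\Gamma_n$ crosses the rectangle $V'=(-3r,3r)\times(r/4,r)$ from bottom to top. So each component of $U_n\cap V'$ misses either the left third or the right third of $V'$. Split the components into two classes accordingly.

By Lemma \ref{lem:subharmonic}, each class gives a subharmonic function on $V'$. That function is at most $M_r$ and vanishes on one third of $V'$. It is therefore at most $(1-c)M_r$ on $(-r,r)\times(r/2,3r/4)$, for a universal $c>0$. On $V'$, the function $\tilde w$ is the maximum of these two functions.

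The sub-mean value inequality for $\tilde w$ on $B(0,4r)$ now gives $w(0)\le(1-c')M_r$, with $c'>0$ universal. As $r\to0$, upper semicontinuity gives $M_r\to w(0)$. Hence $w(0)=0$.
\end{proof}

\subsection{The Dirichlet problem}
Let $h$ be the bounded harmonic function on $\DD$ with boundary values $1,0,\varkappa,\varkappa$ on the four limiting arcs.

\begin{prop}\label{prop:dirichlet}
If $v_n$ are vertices with $\psi_n^{-1}(v_n)\to\xi\in\overline\DD\setminus\{x_1,\dots,x_4\}$, then $H_n(v_n)\to h(\xi)$.
\end{prop}

\begin{proof}
First let $\xi\in\partial\DD$ and put $m=h(\xi)$. By Wolff's lemma there are crosscuts $C_n$ of $\Omega_n$, of length tending to $0$, that cut off $v_n$ and whose preimages are circular arcs shrinking to $\xi$. Along a subsequence, $C_n$ converges to a point $x$.

For a small fixed $R$, let $U_n$ be the component of $\Omega_n\cap B(x,R)$ containing $C_n$. By \eqref{eq:beurling}, it reaches the boundary only along the arc that corresponds to $\xi$. Lemma \ref{lem:boundary} gives $H_n\ge m-o(1)$ at all vertices of the faces and half-faces meeting $C_n$.

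Apply the minimum principle to these vertices together with those cut off by $C_n$. We get $H_n(v_n)\ge m-o(1)$. The opposite inequality is the dual statement.

Now let $\underline h$ and $\overline h$ be the lower and upper limits of $H_n$ in $\Omega$, taken over all sequences of vertices approaching a point. Lemma \ref{lem:subharmonic}, with $m=1$ and $V$ relatively compact in $\Omega$, shows that $\underline h$ is superharmonic. By duality, $\overline h$ is subharmonic.

By the first part and a diagonal argument, $\underline h\circ\psi$ and $\overline h\circ\psi$ have the boundary values of $h$ away from the four marked points. They are bounded, so $\overline h\circ\psi\le h\le\underline h\circ\psi$. This proves the claim for $\xi\in\DD$.
\end{proof}

\subsection{The sign of the normal derivative}

\begin{prop}\label{prop:sign}
No interior point of the third arc has a neighborhood $N$ in $\overline\DD$ such that $h>\varkappa$ on $N\cap\DD$. Dually, no interior point of the fourth arc has a neighborhood on which $h<\varkappa$.
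\end{prop}

\begin{proof}
Suppose that $N$ exists, and shrink it so that it meets only the third arc. Take $\xi\in\DD$ close to the given boundary point. Put $x=\psi(\xi)$ and $r=\dist(x,\partial\Omega)$, which is then small. Let $U_n$ be the component of $\Omega_n\cap B(x,2r)$ containing $x$.

By \eqref{eq:beurling}, the preimage of $\overline U_n$ lies in a fixed compact subset of $N$. So $U_n$ reaches the boundary only along the wired arc $A_3$. Proposition \ref{prop:dirichlet} gives $H_n\ge\varkappa-o(1)$ on $\overline U_n$. It also shows that $H_n$ converges locally uniformly on $B(x,r)$ to a function strictly greater than $\varkappa$.

Choose coordinates in which $x=ir$ and $0\in\partial\Omega$. With $g=\sqrt2\,e^{-i\pi/4}(1-i\zeta/r)$, put
\[
k(\zeta)=\frac12\re\int_0^\zeta g^2\,d\zeta=\im\zeta-\frac{\re(\zeta^2)}{r}+O(|\zeta|^3).
\]
Outside $B(x,r)$ we have $\im\zeta\le|\zeta|^2/(2r)$, and so $k<0$ for small $\zeta\ne0$. Fix a small $\rho$. Then
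\[
K=\{|\zeta|=\rho,\ k\ge0\}
\]
is a compact subset of $B(x,r)$. So there are $\eta,c>0$ such that, for large $n$, $H_n-\eta k\ge\varkappa+c$ at all vertices of $\overline U_n$ close to the circle $|\zeta|=\rho$.

We may assume that $\rho$ is so small that Proposition \ref{prop:barrier} gives $Y_n$ with $H[Y_n]\to\eta k$ on $B(0,2\rho)$. Let $S_n$ be the set of vertices of $\overline U_n$ with $|\zeta|\le\rho$, and let $v_0$ be extremal in $S_n$.

There are points of $\partial\Omega_n$ tending to $0$. The segment from $x$ to such a point first meets $\partial\Omega_n$ near $0$. So $S_n$ contains vertices of $A_3$ tending to $0$, and the minimum of $H_n-H[Y_n]$ on $S_n$ is at most $\varkappa+o(1)$.

Therefore $v_0$ stays away from the circle $|\zeta|=\rho$. By Corollary \ref{cor:comparison} it lies on $A_3$. Since $H_n$ is constant on $A_3$, the vertex $v_0$ maximizes $H[Y_n]$ on $S_n\cap A_3$, and $H[Y_n](v_0)\ge-o(1)$.

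We now walk upward from $v_0$ in the whole map $G_n$, ignoring $\Omega_n$. Given a primal vertex $v_j$, choose an angle at $v_j$ where $Y_n$ changes sign, and let $v_{j+1}$ be the opposite vertex of that face. The function $H[Y_n]$ is smaller at the two dual vertices of the face than at $v_j$. So \eqref{eq:L} gives
\[
H[Y_n](v_{j+1})>H[Y_n](v_j).
\]
The walk therefore leaves the disk $|\zeta|\le\rho$. Its last vertex before doing so satisfies $k\ge-o(1)$. That vertex is close to $K$, and so lies in $U_n$.

Trace the primal diagonals of the walk backward from this vertex. The first point of $\partial\Omega_n$ that we meet lies on $A_3$, which consists of primal diagonals. So it is a vertex $v_j\in S_n\cap A_3$. By the maximality of $H[Y_n](v_0)$, we must have $j=0$.

Thus the open diagonal from $v_1$ to $v_0$ lies in $U_n$, and its face is full. The copy of $v_0$ in this face is extremal, and $Y_n$ changes sign there. This contradicts Lemma \ref{lem:comparison}.
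\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crossing}]
Transport $h$ to $\HH$, so that the four arcs become $(0,u)$, $(u,1)$, $(1,\infty)$ and $(-\infty,0)$. The Poisson formula gives
\[
h(\xi)-\varkappa=\frac{\im\xi}{\pi|\xi|^2}\Big(u-\varkappa+O(1/|\xi|)\Big)\qquad\text{as }\xi\to\infty .
\]
If $\varkappa<u$, then $h>\varkappa$ near a point of the third arc. If $\varkappa>u$, then $h<\varkappa$ near a point of the fourth arc. Proposition \ref{prop:sign} excludes both, so $\varkappa=u$.
\end{proof}

\section{Proof of Theorem \ref{thm:sle}}\label{sec:sle}

Map $\Omega_n$ to $\HH$ by $\psi_n^{-1}$ followed by a convergent sequence of M\"obius maps, so that the interface runs from $0$ to $\infty$. By symmetry we may assume that the free arc goes to the positive half-line. Let $W$ be the Loewner driving function of the image of $\gamma_n$.

After $j$ steps of the interface, let $t_j$ be its capacity time, $W_j$ the driving value and $\mathcal F_j$ the information revealed. Let $f_j$ be the centered Loewner map from $\HH$ onto $\Omega_n$ minus the initial part of the interface. Given $\mathcal F_j$, the rest of $\gamma_n$ is the interface of a Dobrushin domain $\Omega^j_n\subset f_j(\HH)$. This domain is bounded by the original arcs, the revealed open diagonals, the current edge and $b$.

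Fix $T$ and $K$, and consider steps before the capacity time exceeds $T$ or $|W|$ exceeds $K$. For these steps $|f_j'(i)|$ is bounded below, and all error terms $o(1)$ below are uniform. We make three observations.

\begin{enumerate}[label=(\alph*)]
\item By \eqref{eq:beurling}, connected subsets of faces have preimages of spherical diameter $o(1)$ under $f_j$. So one step changes $t$ and $W$ by $o(1)$. Also, the wired and free arcs of $\Omega_n^j$ have preimages within $o(1)$ of the negative and positive half-lines.

\item Take a semicircle centered on the positive half-line and not surrounding $0$. There is a simple path $P$ of primal diagonals of full faces whose preimage is within $o(1)$ of it, and whose two ends are joined by edges to the free arc. Indeed, the dual diagonals cut $\Omega^j_n$ into cells, each containing one primal vertex. List the cells that the semicircle crosses and erase loops. The same construction applies to any circular crosscut with both ends on the free side. Declaring $P$ wired, and discarding the part of the domain on one side of it, produces a quadrilateral domain.

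\item Suppose that the preimages of quadrilateral domains obtained in this way converge, arc by arc, to a Jordan quadrilateral in $\HH$. The maps $f_j$ form a normal family with univalent limits. So along subsequences the domains converge in the sense of Section \ref{sec:terminology}, and Theorem \ref{thm:crossing} gives the limit of their crossing probabilities.
\end{enumerate}

\subsection{The driving function}

\begin{prop}\label{prop:driving}
The process $W$ converges in law, locally uniformly, to $\sqrt{16/3}$ times a standard Brownian motion.
\end{prop}

\begin{proof}
Fix a small $\lambda>0$ and a stopping step $\tau$ as above. Let $\tau'$ be the first later step at which $t-t_\tau\ge\lambda^2$ or $|W-W_\tau|\ge\lambda$. Write $\Delta t$ and $\Delta W$ for the increments from $\tau$ to $\tau'$, and $\Prob$ for the conditional law given $\mathcal F_\tau$. We will prove that, for large $n$,
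\begin{equation}\label{eq:key}
\Exp[\Delta W]=O(\lambda^3),\qquad \Exp\big[(\Delta W)^2-\tfrac{16}3\Delta t\big]=O(\lambda^3),
\end{equation}
with universal constants. The Skorokhod embedding argument of \cite[Section 3.3]{LSW} then gives the proposition, on letting $\lambda\to0$ and then $T,K\to\infty$. That argument uses only \eqref{eq:key} and the smallness of single steps.

We work in the half-plane given by $f_\tau$. The part of the curve between $\tau$ and $\tau'$ stays within $O(\lambda)$ of $0$. Let $g$ be its Loewner map.

Fix $x\in\{1,2\}$ and a small $\rho$. Let $P$ and $P'$ be the paths from (b) for the semicircles about $x$ of radii $\rho$ and $1/4$. Let $\Prob'$ be $\Prob$ conditioned on $P$ being open. Under $\Prob'$,
\[
M_j=\Prob'\big(P\text{ is connected to the wired arc}\mid\mathcal F_j\big)
\]
is a martingale. For $\tau\le j\le\tau'$, it is the crossing probability of the quadrilateral domain obtained from $\Omega_n^j$ by removing the pocket behind $P$.

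Removing a half-disk of radius $\rho$ and uniformizing turns its semicircle into an interval of length $4\rho$. So the limiting cross-ratios at steps $\tau$ and $\tau'$ are
\[
\frac{4\rho}{x}\,(1+O(\rho))\qquad\text{and}\qquad\frac{4\rho\,g'(x)}{g(x)-\Delta W}\,(1+O(\rho)).
\]
The function in Theorem \ref{thm:crossing} is $\frac12\sqrt u\,(1+O(u))$. By (c) and optional stopping,
\[
\Exp'[N]=1+O(\rho)+o(1),\qquad\text{where }N=\Big(\frac{x\,g'(x)}{g(x)-\Delta W}\Big)^{1/2}.
\]

Next we compare $\Prob'$ with $\Prob$. Couple the two measures monotonically, revealing first the cluster of $P$ in the larger configuration. If this cluster does not reach $P'$, then by the Markov property the two configurations can be taken equal beyond $P'$. In that case they give the same value of $N$.

By monotonicity, the probability that the cluster reaches $P'$ is at most the crossing probability of the quadrilateral domain between $P$ and $P'$. By (c), this is $O(\sqrt\rho)+o(1)$. Since $N$ is bounded, we get $\Exp[N]=1+O(\sqrt\rho)+o(1)$. We now take $\rho=\lambda^6$.

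The Loewner equation gives $g(x)=x+2\Delta t/x+O(\lambda^3)$ and $g'(x)=1-2\Delta t/x^2+O(\lambda^3)$. Therefore
\[
N=1+\frac{\Delta W}{2x}+\frac{3}{8x^2}\Big((\Delta W)^2-\frac{16}{3}\Delta t\Big)+O(\lambda^3).
\]
Taking expectations for $x=1$ and $x=2$ yields \eqref{eq:key}.
\end{proof}

\subsection{The curve}
Let $\gamma$ be a curve between two boundary points of a disk or half-plane, and let $x$ be an interior point not on $\gamma$. Let $S$ be the total capacity of $\gamma$ seen from $x$, and let $W^x$ be its radial driving function on $[0,S]$. For two such curves put
\[
d_x(\gamma,\tilde\gamma)=|S-\tilde S|+\sup_{t\ge0}\big|W^x_{t\wedge S}-\tilde W^x_{t\wedge\tilde S}\big|.
\]

\begin{thm}[{Sheffield and Sun \cite[Theorem 1.1 and Corollary 1.6]{SS}}]\label{thm:SS}
Let $\kappa<8$, and let $\gamma_n$ be random simple curves from $a$ to $b$ that touch the boundary only at their ends. Suppose that, for every $x$ in a countable dense set, $\gamma_n$ and its reversal converge in law with respect to $d_x$ to chordal $\SLE_\kappa$ from $a$ to $b$ and from $b$ to $a$ respectively. Then $\gamma_n$ converges in law to chordal $\SLE_\kappa$ in the uniform topology modulo reparametrization.
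\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:sle}]
The reversal of $\gamma_n$ is the interface from $b$ to $a$, to which the same arguments apply. So it suffices to verify convergence with respect to $d_x$ in the forward direction. Fix $x\in\HH$ outside the images of the countably many possible discrete curves.

Write $g_t$ for the chordal Loewner maps and put $Z_t=g_t(x)-W_t$. Let $\tau_\eta$ be the first time at which $\sin\arg Z_t\le\eta$. Almost surely, $\SLE_{16/3}$ avoids $x$ and swallows it at a finite time, and $\tau_\eta$ increases to this time as $\eta\to0$.

Until $x$ is swallowed, the radial capacity and the radial driving function are continuous functions of $Z_t$ and $g_t'(x)$. By Proposition \ref{prop:driving}, we may therefore couple the curves so that their radial data converge uniformly up to the time $\tau_\eta$ of the limit curve, for every $\eta>0$.

It remains to show that little happens to the discrete curve afterward. Stop it at the first step at which $\sin\arg Z\le\eta$. With probability tending to $1$, this step falls between the times $\tau_{2\eta}$ and $\tau_{\eta/2}$ of the limit curve. By choosing $T$ and $K$ large, we may assume with probability close to $1$ that (a)--(c) apply at this step and that $Z$ lies in a fixed compact subset of $\HH$.

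Map the slit domain to $\DD$, sending $x$ to $0$. The tip and the target are then the ends of a boundary arc of length of order $\eta$. By duality we may assume that this short arc is the wired one. Take a primal path $P'$ as in (b) along a circular crosscut of radius $\sqrt\eta$ around it.

By monotonicity and (c), the conditional probability that the wired arc is connected to $P'$ is $O(\eta^{1/4})+o(1)$. Every edge crossed by the interface has its primal end in the cluster of the wired arc. So outside this event, the rest of the interface stays within $O(\sqrt\eta)$ of the tip. It then changes the radial capacity and the radial driving function by $O(\sqrt\eta)$.

Letting $n\to\infty$ and then $\eta\to0$ proves convergence with respect to $d_x$. Theorem \ref{thm:SS} now gives the convergence of $\psi_n^{-1}(\gamma_n)$. If $\psi_n$ converges uniformly on $\overline\DD$, composing with $\psi_n$ gives the convergence of $\gamma_n$.
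\end{proof}

{\footnotesize
\begin{thebibliography}{99}

\bibitem{BS} G.~Barles and P.~E. Souganidis. Convergence of approximation schemes for fully nonlinear second order equations. \emph{Asymptotic Anal.} 4, 1991.

\bibitem{Che} D.~Chelkak. Ising model and s-embeddings of planar graphs. arXiv:2006.14559.

\bibitem{CCK} D.~Chelkak, D.~Cimasoni and A.~Kassel. Revisiting the combinatorics of the 2D Ising model. \emph{Ann. Inst. Henri Poincar\'e D} 4, 2017.

\bibitem{CDHKS} D.~Chelkak, H.~Duminil-Copin, C.~Hongler, A.~Kemppainen and S.~Smirnov. Convergence of Ising interfaces to Schramm's SLE curves. \emph{C. R. Math. Acad. Sci. Paris} 352, 2014.

\bibitem{CLR} D.~Chelkak, B.~Laslier and M.~Russkikh. Dimer model and holomorphic functions on t-embeddings of planar graphs. \emph{Proc. Lond. Math. Soc.} 126, 2023.

\bibitem{CS} D.~Chelkak and S.~Smirnov. Universality in the 2D Ising model and conformal invariance of fermionic observables. \emph{Invent. Math.} 189, 2012.

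\bibitem{CW} D.~Chelkak and Y.~Wei. Strong RSW estimates for the FK-Ising model on s-embeddings. arXiv:2610.11990.

\bibitem{GT} D.~Gilbarg and N.~S. Trudinger. \emph{Elliptic partial differential equations of second order}. Springer, 2001.

\bibitem{Gri} G.~Grimmett. \emph{The random-cluster model}. Springer, 2006.

\bibitem{GJN2} O.~Gurel-Gurevich, D.~C. Jerison and A.~Nachmias. A combinatorial criterion for macroscopic circles in planar triangulations. Preprint, 2019.

\bibitem{GJN} O.~Gurel-Gurevich, D.~C. Jerison and A.~Nachmias. The Dirichlet problem for orthodiagonal maps. \emph{Adv. Math.} 374, 2020.

\bibitem{HS} Z.-X. He and O.~Schramm. Fixed points, Koebe uniformization and circle packings. \emph{Ann. of Math.} 137, 1993.

\bibitem{HY} N.~Holden and P.~Yu. The circle packing and Riemann uniformization embedding of the tree-weighted planar maps converges to Liouville quantum gravity. arXiv:2610.10505.

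\bibitem{HWWM} W.~Huang, R.~Wang, Y.~Wu and D.~Meng. Le Gall's metric conjecture for circle packings of uniform simple triangulations. arXiv:2612.01876.

\bibitem{IS} C.~Imbert and L.~Silvestre. Estimates on elliptic equations that hold only where the gradient is large. \emph{J. Eur. Math. Soc.} 18, 2016.

\bibitem{KC} L.~P. Kadanoff and H.~Ceva. Determination of an operator algebra for the two-dimensional Ising model. \emph{Phys. Rev. B} 3, 1971.

\bibitem{KS} A.~Kemppainen and S.~Smirnov. Random curves, scaling limits and Loewner evolutions. \emph{Ann. Probab.} 45, 2017.

\bibitem{KeS} R.~Kenyon and S.~Sheffield. Dimers, tilings and trees. \emph{J. Combin. Theory Ser. B} 92, 2004.

\bibitem{LSW} G.~F. Lawler, O.~Schramm and W.~Werner. Conformal invariance of planar loop-erased random walks and uniform spanning trees. \emph{Ann. Probab.} 32, 2004.

\bibitem{Lis} M.~Lis. Circle patterns and critical Ising models. \emph{Comm. Math. Phys.} 370, 2019.

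\bibitem{Mah} R.~Mahfouf. Crossing estimates for the Ising model on general s-embeddings. arXiv:2309.08470.

\bibitem{Park} S.~C. Park. Conformal invariance of the FK-Ising model on Lorentz-maximal s-embeddings. arXiv:2512.10142.

\bibitem{Pom} Ch.~Pommerenke. \emph{Boundary behaviour of conformal maps}. Springer, 1992.

\bibitem{SS} S.~Sheffield and N.~Sun. Strong path convergence from Loewner driving function convergence. \emph{Ann. Probab.} 40, 2012.

\bibitem{Smi} S.~Smirnov. Conformal invariance in random cluster models. I. Holomorphic fermions in the Ising model. \emph{Ann. of Math.} 172, 2010.

\end{thebibliography}
}

\end{document}
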